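# Essential normality on bounded symmetric domains: a geometric criterion and invariance under biholomorphisms of varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ding proved that automorphisms of a bounded symmetric domain preserve $p$-essential normality. We determine which quotients of weighted Bergman spaces by polynomial ideals are essentially normal, for all ideals and in every rank. For each finite $p\ge1$ we also determine which are $p$-essentially normal for large weights. It follows that these properties are invariant under uniform biholomorphisms of the *varieties*, which may lie in different domains. The main tool is a localization theorem for the quotient norm.

## 1. Introduction

A commuting tuple $T$ is *$p$-essentially normal* if all $[T_i,T_j^*]$ lie in the Schatten class $\mathcal L^p$. We write $\mathcal L^\infty$ for the compact operators, and say *essentially normal* when $p=\infty$.

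### Known results

**Invariance.** Ding [D1, Theorems 1, 2] proved invariance of $p$-essential normality under automorphisms of an irreducible bounded symmetric domain. Kennedy and Shalit [KS] treated linear isomorphisms of homogeneous varieties in the ball.

**Rank one.** Bruce and Dor-On [BD] and Ding, Fang and Tang [DFT] recently proved the homogeneous Arveson–Douglas conjecture. The preprint [P], whose full text I have not seen, treats polynomial submodules of the Drury–Arveson space. Strongly pseudoconvex manifolds are treated in [D2] under geometric hypotheses. I claim no novelty for the coordinate tuple on the ball.

**Higher rank.** Here the ambient module is not essentially normal, and one must decide which quotients are. The best results I know cover:

- homogeneous ideals on the polydisc [WZ];
- distinguished varieties in weighted Bergman spaces of the bidisc [GWZ1];
- all polynomial ideals in the Hardy space of the bidisc [GWZ2];
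- Kepler and Beurling-type Hardy quotients on irreducible domains [UW, Zh].

For the zero ideal, compactness criteria in terms of oscillation go back to [BBCZ].

### Setting

Let $\Omega=\prod_i\Omega_i\subset\mathbb C^n$ be a bounded symmetric domain, realized as the unit ball of its spectral norm $\|\cdot\|$. The irreducible factor $\Omega_i$ has rank $\nu_i$, genus $N_i$ and Jordan determinant $\Delta_i$. A *weight* is a tuple $\gamma$ with all $\gamma_i>-1$. Let $A^2_\gamma$ be the Bergman space of the probability measure $d\mu=c\prod_i\Delta_i(z,z)^{\gamma_i}dv$. Let $d$ be the Kobayashi distance, so that $\tanh d(0,z)=\|z\|$, and let $D(a,r)$ denote its open balls.

Let $I\subset\mathbb C[z]$ be **any** ideal. Write $V$ for its zero set in $\Omega$, $\mathcal I=I\mathcal O_\Omega$ for its ideal sheaf, and $X=(V,\mathcal O/\mathcal I)$ for the possibly nonreduced complex space it defines. Put $Q_\gamma=A^2_\gamma\ominus I$. For $F\in H^\infty(\Omega)^l$, let $S_F$ be the compression to $Q_\gamma$ of $(M_{F_1},\dots,M_{F_l})$.

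For $a\in V$ and $r,t>0$ define
$$
\omega_r(F;a)=\max_j\ \inf_{q\in I}\ \sup_{D(a,r)}|F_j-F_j(a)-q|,
$$
$$
\theta_{r,t}(F;a)=\omega_r(F;a)+\sup_{b\in V}|F(b)-F(a)|\,e^{-t\,d(a,b)} .
$$
These functions do not involve the weight. We write $u\in c_0(V)$ if $u(a)\to0$ as $\|a\|\to1$ in $V$. We write $u\in\ell^q(V)$ if $\sum_{a\in\Gamma}|u(a)|^q<\infty$ for every $d$-separated set $\Gamma\subset V$.

### New results

**Theorem A (criterion).**

1. For every weight, $S_F$ is essentially normal if and only if $\omega_r(F;\cdot)\in c_0(V)$ for all $r$. Equivalently, $\theta_{r,t}(F;\cdot)\in c_0(V)$ for some $r,t$.
2. For $1\le p<\infty$ the following are equivalent:
   - (a) $S_F$ is $p$-essentially normal for some weight;
   - (b) $\theta_{r,t}(F;\cdot)\in\ell^{2p}(V)$ for some $r,t$;
   - (c) $S_F$ is $p$-essentially normal whenever $\min_i\gamma_i$ is large enough.

   Given (b), the condition $\min_i\gamma_i>2t-1$ suffices in (c).
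3. If the coordinate tuple $S_z$ is essentially normal, then for every weight it is $p$-essentially normal for some finite $p$.

Now let $\Omega',I',X'$ be a second set of data. Call a biholomorphism $\phi:X\to X'$ *uniform* if there are $r,C>0$ such that the following hold for $\phi$, and likewise for $\phi^{-1}$:

- (U1) $d'(\phi a,\phi b)\le C\,d(a,b)+C$ for all $a,b\in V$;
- (U2) for each $a\in V$, the restriction of $\phi$ to $X\cap D(a,r)$ is induced by a holomorphic map $\Phi_a:D(a,r)\to\Omega'$.

These conditions are automatic if $\phi$ and $\phi^{-1}$ are induced by holomorphic maps $\Omega\to\Omega'$ and $\Omega'\to\Omega$. Those maps need not be injective, and the domains may differ in dimension and rank. The case in [D1] is that of an automorphism of $\Omega$.

**Theorem B (invariance).** Let $\phi:X\to X'$ be uniform. Let $F\in H^\infty(\Omega)^l$ and $F'\in H^\infty(\Omega')^l$ satisfy $F=F'\circ\phi$ on $X$.

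1. For arbitrary weights on the two domains, $S_F$ is essentially normal if and only if $S_{F'}$ is.
2. Let $1\le p<\infty$. If one of the tuples is $p$-essentially normal for one weight, then both are for all large weights.
3. Suppose the components of $\phi$ and $\phi^{-1}$ extend to functions holomorphic near $\overline\Omega$ and $\overline{\Omega'}$ respectively. Then (1) and (2) also hold for the two coordinate tuples.

Both theorems rest on the following estimate. It needs no smoothness, reducedness or transversality.

**Theorem C (localization).** Let $r>0$, and let $\Gamma$ be a maximal $r/4$-separated subset of $V$. For $f\in A^2_\gamma$,
$$
\operatorname{dist}_{A^2_\gamma}(f,I)^2\asymp\sum_{a\in\Gamma}\ \inf_{q\in I}\int_{D(a,r)}|f-q|^2d\mu .
$$

In particular, by fact (R) below, the closure of $I$ is $A_\gamma^2\cap\mathcal I(\Omega)$. For radical $I$ this is the module of all functions vanishing on $V$, an equality left open in [D1, §4].

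**Corollary D.**

1. Suppose the scheme defined by $I$ meets each boundary face of $\Omega$ in the empty set or in one reduced point. Then for every weight, $S_z$ is $p$-essentially normal for some finite $p$.
2. Suppose $\overline V\cap\partial\Omega$ lies in the Shilov boundary and all $\gamma_i>1$. Then $S_z$ is $p$-essentially normal for all $p\ge1$ with $p>\dim V$.

Section 8 shows that, for finite $p$, the restriction to large weights in Theorems A and B cannot be dropped. It also shows that in rank two the exponent in Theorem A(3) can be arbitrarily large with $\Omega$, $\gamma$ and $\dim V$ fixed.

These results concern Bergman spaces and polynomial ideals. The remaining cases of Ding's two theorems are contained in the next statement. It is much softer and may be known to experts.

**Proposition E.** Let $1\le p\le\infty$, and let $F$ be holomorphic near the Taylor spectrum of a commuting tuple $T$. If $T$ is $p$-essentially normal, so is $F(T)$. The converse holds if $F$ is biholomorphic near the spectrum.

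### Methods and credit

Compactness of families of ideals with fixed Hilbert function is a key idea in [BD] and [DFT]. The latter also uses perturbed weighted division and Čech patching. I combine these ideas with an affine-equivariant Koszul complex and the weighted integral formulas of Berndtsson and Andersson, in the form given in [An]. The explicit kernels are what remove the need for homogeneity and strict pseudoconvexity.

## 2. Preliminaries

See [Lo, FK] for standard facts on symmetric domains. Implicit constants may depend on $\Omega,\gamma,I$ and on fixed radii, but never on points.

Put $\lambda_i=N_i+\gamma_i>1$ and $t_0=\sum\nu_i\lambda_i$. The reproducing kernel is $K=\prod\Delta_i^{-\lambda_i}$. Set
$$
k_a=\frac{K(\cdot,a)}{K(a,a)^{1/2}},\qquad \kappa_i(z,w)=\frac{\sqrt{\Delta_i(z,z)\Delta_i(w,w)}}{|\Delta_i(z,w)|},\qquad \kappa(z,w)=|\langle k_z,k_w\rangle|=\prod_i\kappa_i^{\lambda_i}.
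$$
The functions $d,\kappa_i$ and the measure $d\tau=K(z,z)\,d\mu$ are invariant under the transitive group $\operatorname{Aut}_0(\Omega)$. In particular, balls of fixed radius centred on a separated set have bounded overlap.

We have $\Delta_i(z,z)=\prod_{j\le\nu_i}(1-s_{ij}^2)$, where the singular values $s_{ij}$ have maximum $\|z\|$. Hence
$$
e^{-t_0d}\le\kappa,\qquad \prod_i\kappa_i\le 2e^{-d}. \tag{2.1}
$$
Since $\Delta_i$ has no zeros on $\Omega\times\overline\Omega$, moving $a$ to $0$ gives $\kappa_i(z,w)\asymp\kappa_i(a,w)$ for $z\in D(a,r)$ and $w\in\Omega$. Thus, for $z\in D(a,r)$,
$$
\kappa(z,w)\asymp\kappa(a,w),\qquad \Delta_i(z,z)\asymp|\Delta_i(z,a)|\asymp\Delta_i(a,a). \tag{2.2}
$$

**Lemma 2.1.** Let $0\le u<1+\min\gamma_i$, and let $\Gamma\subset\Omega$ be separated. The kernel $\kappa e^{ud}$ defines bounded operators $\ell^2(\Gamma)\to L^2(\tau)$ and $\ell^2(\Gamma)\to\ell^2(\Gamma)$.

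*Proof.* By (2.1), $(\kappa e^{ud})(z,0)\lesssim\prod\Delta_i(z,z)^{(\lambda_i-u)/2}$. Since $\lambda_i-u>N_i-1$, this function lies in $L^q(\tau)$ for some $q\in[1,2)$.

The Kunze–Stein theorem [Co] says that $L^q*L^2\subset L^2$ for $1\le q<2$ on a connected semisimple Lie group with finite centre. So our invariant kernel is bounded on $L^2(\tau)$. Apply it to functions constant on small disjoint balls around the points of $\Gamma$, and use (2.2). ∎

If $g\in\operatorname{Aut}_0(\Omega)$ and $g(0)=a$, then $f\mapsto(f/k_a)\circ g$ is unitary from $A^2(D(a,r),\mu)$ onto $A^2(D(0,r),\mu)$. It follows that
$$
\sup_{D(a,r)}|f|^2\lesssim K(a,a)\int_{D(a,2r)}|f|^2d\mu. \tag{2.3}
$$
It also follows that the restriction $E_a:A^2(D(a,2r),\mu)\to A^2(D(a,r),\mu)$ has singular values independent of $a$. It is trace class, being a product of two Hilbert–Schmidt restrictions.

By homogeneous expansion, holomorphic functions on $D(a,r)=g(\tanh r\cdot\Omega)$ are locally uniform limits of polynomials in $g^{-1}$, hence of polynomials. Together with Cartan's Theorem B this gives:

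**(R)** Every section of $\mathcal I$ on $D(a,r)$ is a locally uniform limit of elements of $I$.

**Convex geometry.** Let $|\cdot|_a$ be the complex norm whose open unit ball is $\{v:a+\overline{\mathbb D}v\subset\Omega\}$. Call a complex linear form $L$ *admissible at $a$* if $\operatorname{Re}L(z-a)<1$ on $\Omega$. By convexity, $|v|_a=\max|L(v)|$ over admissible $L$. The Schwarz lemma, applied to affine discs and to admissible forms, gives
$$
\tanh d(a,z)\le|z-a|_a\le e^{2d(a,z)}-1. \tag{2.4}
$$
If $|b-a|_a\le1/2$, the triangle inequality gives $|v|_b\le2|v|_a$. Using this twice, we obtain
$$
\tfrac12|v|_a\le|v|_b\le2|v|_a\qquad\text{if }d(a,b)\le1/10. \tag{2.5}
$$
The polynomial $\Delta_i(\cdot,a)/\Delta_i(a,a)$ has degree at most $\nu_i$. By (2.2) and (2.4) it is uniformly bounded where $|z-a|_a\le1/2$. It is therefore $O((1+|z-a|_a)^{\nu_i})$ everywhere, and so
$$
(1+|z-a|_a)^{-t_0}\lesssim |K(z,a)|/K(a,a)\qquad(z,a\in\Omega). \tag{2.6}
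$$

Using an Auerbach basis, choose a linear map $A_a$ with $|x|\le|A_ax|_a\le n|x|$. We call $T_ax=a+A_ax$ the *coordinates at $a$*.

## 3. Division, uniformly over all affine changes of variable

Let $P_k$ be the space of polynomials in $z$ of degree at most $k$, with the monomials orthonormal. Let $\Lambda^k$ be the space of constant $(k,0)$-forms in a second variable $\zeta$. For an ideal $J$ and an integer $m\ge n$, put
$$
\mathcal E_k(J)=\frac{P_{m-k}}{J\cap P_{m-k}}\otimes\Lambda^k,\qquad \mathcal C_k(J)=\mathbb C[\zeta]\otimes\mathcal E_k(J)\qquad(0\le k\le n),
$$
and $\mathcal C_k=0$ for $k>n$. Give $\mathcal E_k(J)$ the quotient Hilbert norm.

Let $\iota:\mathcal C_{k+1}\to\mathcal C_k$ be contraction with $2\pi i\sum_j(\zeta_j-z_j)\,\partial/\partial\zeta_j$. An invertible affine map $T$, acting on both $z$ and $\zeta$, preserves this vector field. Hence pullback is an isomorphism of complexes $\mathcal C_\bullet(I)\to\mathcal C_\bullet(T^*I)$.

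**Lemma 3.1.** There are constants $m,B,C$, depending only on $I$, such that the following hold for every $J=T^*I$.

1. The sequence $0\to\mathcal C_n\to\dots\to\mathcal C_0\to\mathbb C[\zeta]/J\to0$ is exact, where the last map sets $z=\zeta$.
2. Every $y\in\iota\mathcal C_{k+1}$, $k\ge0$, equals $\iota x$ for some $x$ with $\sup_{|\zeta|\le1}|x(\zeta)|\le C\sup_{|\zeta|\le B}|y(\zeta)|$.

*Proof.* **A compact family.** Let $\mathcal R=\mathbb C[z_0,\dots,z_n]$, and identify $\mathcal R_k$ with $P_k$ by setting $z_0=1$. Let $\mathcal H$ be the set of homogeneous ideals of $\mathcal R$ with the same Hilbert function as the homogenization of $I$. It contains the homogenization of every $T^*I$. It is closed in a product of Grassmannians, so it is compact.

By the Bigatti–Hulett theorem [Bi, Hu], the graded Betti numbers of each $\mathbf J\in\mathcal H$ are bounded by those of the lexicographic ideal in $\mathcal H$. We can therefore fix $m\ge n$ such that, for all $\mathbf J\in\mathcal H$, every generator in the minimal free resolution $\mathcal F_\bullet$ of $\mathcal R/\mathbf J$ has degree at most $m$.

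For $\mathbf J\in\mathcal H$ define $\mathcal C_k=\mathbb C[\zeta]\otimes(\mathcal R/\mathbf J)_{m-k}\otimes\Lambda^k$, using $z_0\zeta_j-z_j$ in place of $\zeta_j-z_j$. For homogenized ideals this is the previous complex.

**Exactness.** Give $\zeta$ degree zero. The Koszul complex of the regular sequence $(z_0\zeta_j-z_j)_j$ in $\mathcal R[\zeta]$ is a free graded $\mathcal R$-resolution of $\mathbb C[\zeta,z_0]$. Hence
$$
H_k(\mathcal C_\bullet)=\operatorname{Tor}^{\mathcal R}_k(\mathcal R/\mathbf J,\mathbb C[\zeta,z_0])_m .
$$
Under $\zeta_j=z_j/z_0$, the module $\mathbb C[\zeta,z_0]$ is the part of $\mathcal R[z_0^{-1}]$ in nonnegative degrees. By the choice of $m$,
$$
(\mathcal F_\bullet\otimes_{\mathcal R}\mathbb C[\zeta,z_0])_m=(\mathcal F_\bullet[z_0^{-1}])_m.
$$
Localization is exact. Thus, for every $\mathbf J\in\mathcal H$, we have $H_k=0$ for $k>0$, and $H_0$ is the dehomogenized quotient. This proves (1).

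**Division for one ideal.** Fix $\mathbf J_0\in\mathcal H$. Near $\mathbf J_0$, trivialize the Hermitian bundles $(\mathcal R/\mathbf J)_{m-k}$ continuously and isometrically. The differentials become matrices that are affine in $\zeta$ and continuous in $\mathbf J$. Write $\iota_0$ for the differential at $\mathbf J_0$.

Order the monomials $\zeta^\alpha e_i$ of each $\mathcal C_k$ first by position and then lexicographically. Take Gröbner bases of the modules $\iota_0\mathcal C_{k+1}$, and use the norms
$$
\Big\|\sum c_{\alpha i}\zeta^\alpha e_i\Big\|=\sum|c_{\alpha i}|\,b^\alpha w_i .
$$
Choose $b_1\gg\dots\gg b_n\gg1$, and then $w_1\gg w_2\gg\cdots$. We can arrange that the tail of each basis element has at most half the norm of its leading term.

A division step then removes a term of some norm $s$ and adds terms of total norm at most $s/2$. When $y\in\iota_0\mathcal C_{k+1}$ is reduced to zero, the removed terms therefore have total norm at most $2\|y\|$. Lifting the finitely many basis elements, we get $y=\iota_0x$ with $\|x\|\le C_0\|y\|$.

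**Perturbation.** Let $x\in\mathcal C_{k+1}$. By the last step and exactness, $x=x'+\iota_0v$ with $\|x'\|\le C_0\|\iota_0x\|$ and $\|v\|\le C_1\|x\|$. For $\mathbf J$ near $\mathbf J_0$ we have $(C_0+C_1)\|\iota-\iota_0\|\le1/2$, and so
$$
\|x-\iota v\|\le C_0\|\iota x\|+\tfrac12\|x\|.
$$
Now $x-\iota v$ and $x$ have the same image $y$. Hence the infimum of the norms of the preimages of $y$ is at most $2C_0\|y\|$.

Our norm dominates a multiple of the supremum on the unit ball. By Cauchy's estimates, it is dominated by a multiple of the supremum on the polydisc of polyradius $2b$. This proves (2) near $\mathbf J_0$, and compactness of $\mathcal H$ finishes the proof. ∎

From now on $\mathcal C_k=\mathcal C_k(I)$. Let $|\cdot|_a$ also denote the norm on $\mathcal E_k(I)$ transported from $\mathcal E_k(T_a^*I)$. By (2.5), the norms at $a$ and $b$ are uniformly equivalent when $d(a,b)\le1/10$. Put $\|x\|_{a,s}=\sup_{\zeta\in D(a,s)}|x(\zeta)|_a$.

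Apply Lemma 3.1 to $x\mapsto T_a(\varepsilon x)$, where $\varepsilon$ is small and depends only on $s$. With (2.4) this gives:

**(D)** For each $s>0$ there are $s'\in(0,s)$ and $C_s$ such that, for every $a\in\Omega$, each $y\in\iota\mathcal C_{k+1}$ equals $\iota x$ with $\|x\|_{a,s'}\le C_s\|y\|_{a,s}$.

## 4. Proof of Theorem C

Bounded overlap shows that the right side is at most a constant times the left side. Both sides are thus squares of continuous seminorms. It suffices to prove the other inequality for a polynomial $f$.

Put $s_0=r/8$ and $s_k=(s_{k-1}/2)'$, in the notation of (D). Choose $\sigma>0$ with $4\sigma\le\min(s_n/2,1/10)$, and let $\Lambda$ be a maximal $\sigma$-separated subset of $\Omega$.

Transporting one bump function by automorphisms and normalizing gives a smooth partition of unity $(\chi_a)_{a\in\Lambda}$, with $\chi_a\ge0$ supported in $D(a,2\sigma)$. These functions are uniformly Lipschitz for $d$. By (2.4) and (2.5), $\bar\partial\chi_a$ is uniformly bounded in the coordinates at $a$.

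Take any $q_a\in I$, $a\in\Lambda$, with all but finitely many equal to zero. Set $e_a=\sup_{D(a,s_0)}|f-q_a|$. We will prove
$$
\operatorname{dist}(f,I)^2\lesssim\sum_{a\in\Lambda}e_a^2/K(a,a). \tag{4.1}
$$

### Step 1: a reproducing form

On forms in $\zeta$, let $\nabla=\iota-\bar\partial$. This is an antiderivation with $\nabla^2=0$.

Using a $\frac12$-net in the unit sphere of $|\cdot|_a$, choose at most $5^{2n}$ forms $L_{a,j}$, admissible at $a$, with $\max_j|L_{a,j}(v)|\ge|v|_a/2$ for all $v$. Fix an integer $M\ge m+t_0+2n+2$ and define the locally finite product
$$
g(\zeta,z)=\prod_{a,j}\Big(1+\nabla\frac{\chi_a(\zeta)\,dL_{a,j}(\zeta)}{8\pi i}\Big)^{-M}.
$$
The scalar part of each bracket is $1+\frac14\chi_a(\zeta)L_{a,j}(\zeta-z)$. Its real part exceeds $1/2$ for all $z\in\Omega$, because $|\zeta-a|_a\le1/4$ on $\operatorname{supp}\chi_a$. So $g$ is a smooth sum of $(k,k)$-forms and is holomorphic in $z$. Moreover $\nabla g=0$, and the scalar part of $g$ equals $1$ at $\zeta=z$.

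At each $\zeta$, boundedly many factors are nontrivial, and some $\chi_b(\zeta)$ is bounded below. Hence, in the coordinates at $a$,
$$
|g(\zeta,z)|\lesssim(1+|z-a|_a)^{-M}\qquad(\zeta\in\operatorname{supp}\chi_a,\ z\in\Omega). \tag{4.2}
$$

Let $u$ be the full Bochner–Martinelli form at $z$. It is smooth away from $z$ and satisfies $\nabla u=1-[z]$ as a current [An]. Integrals of forms will mean integrals of their $(n,n)$ parts. For $\psi\in C_c^\infty(\Omega)$ equal to $1$ near $z$, Stokes' theorem applied to $\psi u\wedge fg$ gives
$$
f(z)=\int(\psi-\bar\partial\psi\wedge u)\wedge fg .
$$
The triangle inequality gives
$$
|z-\zeta|_\zeta\ge\frac{\|\zeta\|-\|z\|}{1-\|\zeta\|},\qquad |v|_\zeta\le\frac{\|v\|}{1-\|\zeta\|}.
$$
So for fixed $z$, (4.2) shows that the Euclidean coefficients of $g$ are $O((1-\|\zeta\|)^{M-2n})$. Take $0\le\psi\le1$ with $\psi=1$ on $(1-\varepsilon)\Omega$ and $|d\psi|\lesssim1/\varepsilon$. Letting $\varepsilon\to0$ yields
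$$
f(z)=\int_\Omega f(\zeta)\,g(\zeta,z). \tag{4.3}
$$

### Step 2: patching the local data

Call $\mathbf a=(a_0,\dots,a_k)\in\Lambda^{k+1}$ a *simplex* if $\bigcap_i D(a_i,2\sigma)\neq\emptyset$. Let $\check\partial$ be the Čech coboundary.

Put $x^0_a=(f-q_a)(\zeta)\otimes[1]\in\mathcal C_0$. For $1\le k\le n$ we construct finitely supported $k$-cochains $x^k$ with values in $\mathcal C_k$ such that
$$
\iota x^k=\check\partial x^{k-1},\qquad \|x^k_{\mathbf a}\|_{a_0,s_k}\lesssim\max_ie_{a_i}. \tag{4.4}
$$
The element $y=(\check\partial x^{k-1})_{\mathbf a}$ maps to zero in $\mathbb C[\zeta]/I$ if $k=1$, and satisfies $\iota y=0$ if $k>1$. So $y\in\iota\mathcal C_k$ by Lemma 3.1(1). Since $d(a_i,a_j)<4\sigma\le s_{k-1}/2$, induction gives $\|y\|_{a_0,s_{k-1}/2}\lesssim\max_i e_{a_i}$. Now apply (D), choosing $x^k_{\mathbf a}=0$ when $y=0$.

Exactness likewise gives finitely supported $k$-cochains $w^k$ with values in $\mathcal C_{k+1}$ such that
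$$
x^0=f(\zeta)\otimes[1]+\iota w^0,\qquad x^k=\check\partial w^{k-1}+\iota w^k\quad(1\le k\le n).
$$
Here $w^n=0$. We need no bounds on the $w^k$.

For a $k$-cochain $c$ put
$$
\Theta c=\sum_{\mathbf a}\chi_{a_0}\,\bar\partial\chi_{a_1}\wedge\dots\wedge\bar\partial\chi_{a_k}\wedge c_{\mathbf a}.
$$
Since $\sum\chi_a=1$ and each $c_{\mathbf a}$ is holomorphic in $\zeta$, we have $\bar\partial\Theta c=\Theta\check\partial c$. Also $\iota\Theta c=(-1)^k\Theta\iota c$. Consequently the $\mathbb C[z]/I$-valued forms
$$
\Xi=\sum_k(-1)^{k(k+1)/2}\,\Theta x^k,\qquad W=\sum_k(-1)^{k(k-1)/2}\,\Theta w^k
$$
satisfy $\Xi=f(\zeta)+\nabla W$.

### Step 3: a small representative of $f$

Lift $\Xi$ and $W$ to $\mathbb C[z]$-valued forms $\tilde\Xi$ and $\tilde W$ as follows. In $x^0$, replace $[1]$ by $1$. In every other term, use the representative of least norm in the coordinates at $a_0$, which is a linear operation.

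The form $\tilde\Xi-f(\zeta)-\nabla\tilde W$ has compact support and takes values in $I\cap P_m$. It is thus a finite sum $\sum_j p_j(z)\alpha_j(\zeta)$, with $p_j\in I$ and $\alpha_j$ compactly supported. Stokes' theorem gives $\int\nabla\tilde W\wedge g=0$. By (4.3),
$$
H(z):=\int_\Omega\tilde\Xi\wedge g=f(z)+\sum_jp_j(z)\int_\Omega\alpha_j\wedge g .
$$
The last integrals are bounded holomorphic functions of $z$. Since polynomials are dense in $A^2_\gamma$, the function $H-f$ lies in the closure of $I$.

Let $\hat e_a=\max\{e_b:b\in\Lambda,\ d(a,b)<4\sigma\}$, and consider a term of $\tilde\Xi$ with $a_0=a$. In the coordinates at $a$, it is supported in a fixed ball. By (4.4) it is a polynomial in $z$ of degree at most $m$ with coefficients $O(\hat e_a)$. There are boundedly many such terms for each $a$. Therefore (4.2) and (2.6) give
$$
|H(z)|\lesssim\sum_a\hat e_a(1+|z-a|_a)^{m-M}\lesssim K(z,z)^{1/2}\sum_a\frac{\hat e_a}{K(a,a)^{1/2}}\,\kappa(z,a).
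$$
Lemma 2.1 and (2.2) yield $\|H\|^2\lesssim\sum e_a^2/K(a,a)$. This proves (4.1).

### Step 4: conclusion

By (4.1) and (2.3),
$$
\operatorname{dist}(f,I)^2\lesssim\sum_{a\in\Lambda}\int_{D(a,r/4)}|f-q_a|^2d\mu .
$$
The series converges when all $q_a=0$, so we may take the infimum over $q_a\in I$ term by term. By (R), the infimum is zero if $D(a,r/2)$ misses $V$. Otherwise $D(a,r/4)\subset D(b,r)$ for some $b\in\Gamma$, and each $b$ arises from boundedly many $a$. ∎

## 5. Proof of Theorem A

Write $S_j$ for $S_{F_j}$. The closure of $I$ is invariant under $H^\infty(\Omega)$, so the $S_j$ commute.

### Necessity in (1) and (2)

For $a\in V$ we have $k_a\in Q_\gamma$ and $S_j^*k_a=\overline{F_j(a)}k_a$. Hence
$$
\eta(a)^2:=\sum_j\langle[S_j^*,S_j]k_a,k_a\rangle=\sum_j\operatorname{dist}\big((F_j-F_j(a))k_a,\,I\big)^2 .
$$
For $q\in I$, the reproducing property gives
$$
\big|F_j(z)-F_j(a)-q(z)/k_a(z)\big|\le\|(F_j-F_j(a))k_a-q\|\,/\,\kappa(z,a).
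$$
The function $q/k_a$ is a section of $\mathcal I$. By (R) and (2.1),
$$
\omega_r(F;a)\le e^{t_0r}\eta(a),\qquad |F(b)-F(a)|\,\kappa(a,b)\le\eta(a)\quad(b\in V). \tag{5.1}
$$
So $\theta_{r,t_0}\lesssim\eta$ **for every** $r$.

If the commutators are compact, then $\eta\in c_0(V)$, because $k_a\to0$ weakly as $\|a\|\to1$. Suppose they lie in $\mathcal L^p$. For separated $\Gamma$, the family $(k_a)_{a\in\Gamma}$ is the image of an orthonormal basis under a bounded operator, by (2.3). The diagonal of an $\mathcal L^p$ operator is $p$-summable, so $\eta\in\ell^{2p}(V)$.

### Sufficiency in (1) and (2)

Since $F$ is bounded, the condition $\theta_{r,t}\in c_0(V)$ does not depend on $t$. It holds if every $\omega_R$ lies in $c_0(V)$, because
$$
\theta_{r,t}\le\omega_r+\sqrt l\,\omega_R+2\|F\|_\infty e^{-tR}.
$$
So in both cases we may assume that $2t<1+\min\gamma_i$ and that $\theta=\theta_{r,t}$ lies in $\ell^{2p}(V)$, read as $c_0(V)$ when $p=\infty$.

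Take $\Gamma$ as in Theorem C. Let $\mathcal K_a$ be the closure of the polynomials in $L^2(D(a,r),\mu)$ modulo the closure of $I$, with quotient map $\pi_a$. Let $R_a$ be restriction from $A^2_\gamma$ to $A^2(D(a,2r),\mu)$. Put
$$
\rho_a=\pi_aE_aR_a,\qquad \rho=(\rho_a):A^2_\gamma\to\mathcal K=\bigoplus_{a\in\Gamma}\mathcal K_a .
$$
By Theorem C, $\rho$ vanishes on $Q_\gamma^\perp$ and is bounded below on $Q_\gamma$. The operator $R_aR_b^*$ has integral kernel $K$, so (2.2) gives $\|R_a\rho_b^*\|\lesssim\kappa(a,b)$.

Let $Z_j=\bigoplus_aF_j(a)$. Below, $Z$ and $Z'$ stand for any of the commuting normal operators $Z_j,Z_j^*$. Define
$$
\mathcal A_0=\{T\in B(\mathcal K):[T,Z]\in\mathcal L^{2p}\text{ for all }Z\},\qquad
\mathcal A_1=\{T\in\mathcal L^{2p}:[T,Z]\in\mathcal L^{p}\text{ for all }Z\}.
$$
With the graph norms, $\mathcal A_0$ is an inverse-closed Banach $*$-algebra. By Hölder's inequality, $\mathcal A_1$ is a self-adjoint Banach bimodule over it. Put
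$$
G=\rho\rho^*,\qquad Y_j=(\rho M_{F_j}-Z_j\rho)\rho^* .
$$

**Claim.** The operators $[G,Z]$ and $Y_j$ belong to $\mathcal A_1$.

The blocks of $G$ are $\pi_aE_aR_a\rho_b^*$. Those of $Y_j$ are $u_aG_{ab}$, where $u_a$ is multiplication by $F_j-F_j(a)$ on $\mathcal K_a$. Elements of $I$ act as zero on $\mathcal K_a$, so $\|u_a\|\le\theta(a)$. Taking a commutator with $Z$ multiplies the $(a,b)$ block by a scalar of modulus at most $\theta(a)e^{td(a,b)}$.

Take $k=1$ for $[G,Z]$ and $Y_j$, and $k=2$ for $[[G,Z],Z']$ and $[Y_j,Z]$. Each of these operators factors as
$$
\Big(\bigoplus_a\theta(a)^k\,v_a\pi_aE_a\Big)T',\qquad \|v_a\|\le1,\quad\|T'_{ab}\|\lesssim\kappa(a,b)e^{2td(a,b)} .
$$
The operator $T'$ is bounded by Lemma 2.1. The diagonal factor lies in $\mathcal L^{2p/k}$, since the trace norm of $E_a$ is independent of $a$. This proves the claim.

Since $\rho$ has closed range, $0$ is not an accumulation point of the spectrum of $G$. Let $\Pi$ be the range projection, and define $G^{-1/2}$ to be zero on $\ker G$. Each of $\Pi$, $G^{1/2}$, $G^{-1/2}$ is $h(G)$ for a function $h$ holomorphic near the spectrum. For these functions,
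$$
[h(G),Z]=\frac1{2\pi i}\oint h(\xi)(\xi-G)^{-1}[G,Z](\xi-G)^{-1}d\xi\in\mathcal A_1 .
$$

The operator $U=G^{-1/2}\rho$ maps $Q_\gamma$ unitarily onto $\Pi\mathcal K$, and
$$
US_jU^*=G^{-1/2}(Z_jG+Y_j)G^{-1/2}=\Pi Z_j\Pi+B_j,
$$
where
$$
B_j=G^{-1/2}[Z_j,G^{1/2}]\Pi+G^{-1/2}Y_jG^{-1/2}=\Pi B_j\Pi\in\mathcal A_1.
$$
Thus $U[S_i,S_j^*]U^*$ is a sum of terms of the following three types and their adjoints:
$$
\Pi Z_j^*(1-\Pi)Z_i\Pi-\Pi Z_i(1-\Pi)Z_j^*\Pi,\qquad \Pi[Z_i,B_j^*]\Pi,\qquad [B_i,B_j^*].
$$
The first and third are sums of products of two $\mathcal L^{2p}$ operators. The second lies in $\mathcal L^p$ by the definition of $\mathcal A_1$. This proves (1) and (2).

### Proof of (3)

We use standard facts on semialgebraic sets [BCR, vdD], including semialgebraic choice and the following form of the Łojasiewicz inequality.

**(L)** A bounded semialgebraic function $u\in c_0(V)$ is $O((1-\|a\|)^c)$ for some $c>0$.

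To see this, apply the Puiseux expansion to $s\mapsto\sup\{|u(a)|:1-\|a\|\le s\}$.

We may assume that $V$ is not compact, since otherwise its separated subsets are finite. By (2.3) with $f=1$, the function $(1-\|a\|)^{t_0}\le K(a,a)^{-1}$ lies in $\ell^1(V)$. So it suffices to bound $\theta_{r,t}(z;a)$ by a positive power of $1-\|a\|$, for one $r$ and one small rational $t$.

The spectral norm and the Möbius transformations are semialgebraic, hence so is $e^{d(a,b)}$. Therefore (1) and (L) give the required bound for the second summand of $\theta_{r,t}$. The first summand is an infimum over polynomials of unbounded degree and needs a further argument.

Choose $A_a$ semialgebraically. Let $\Pi_a$ be the orthogonal projection of $P_m$ onto $T_a^*I\cap P_m$. The map $\xi(a)=(A_a,\Pi_a)$ is bounded and semialgebraic. Let $\Sigma$ be the compact semialgebraic set of its limit points as $\|a\|\to1$ in $V$. By (L),
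$$
\operatorname{dist}(\xi(a),\Sigma)\lesssim(1-\|a\|)^c. \tag{5.2}
$$

**Claim.** There are $s,C>0$ with the following property. For each $(A,\Pi)\in\Sigma$ and each $j$, there is a holomorphic map $u:\{|x|<s\}\to P_m$ with $|u|\le C$ and $(Ax)_j=(\Pi u(x))(x)$.

Take $a_k\in V$ with $\|a_k\|\to1$ and $\xi(a_k)\to(A,\Pi)$. By (1) there are $q_k\in I$ with
$$
\sup_{D(a_k,1)}|z_j-(a_k)_j-q_k|\to0.
$$
For large $k$, the $q_k$ are bounded on these balls by a constant depending only on $\Omega$. By (D), $q_k(\zeta)\otimes[1]=\iota y_k$, with $y_k$ uniformly bounded on a ball of fixed radius about $a_k$.

Let $\tilde y_k$ be the lift of least norm. The function $q_k(\zeta)-\iota\tilde y_k(\zeta)$ takes values in $I\cap P_m$, and it equals $q_k(\zeta)$ when $z=\zeta$. Pull it back by $T_{a_k}$ and apply Montel's theorem. The limit is the required $u$.

Now let $a\in V$, and take the point $(A,\Pi)\in\Sigma$ nearest to $\xi(a)$. The function $x\mapsto(\Pi_au(x))(x)$ is a section of the ideal sheaf of $T_a^*I$ on $\{|x|<s\}$. It differs from $(A_ax)_j$ by $O(\operatorname{dist}(\xi(a),\Sigma))$.

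Choose $r$ so that $D(a,2r)\subset T_a\{|x|<s\}$ for all $a$. Then (R) and (5.2) give $\omega_r(z;a)\lesssim(1-\|a\|)^c$. ∎

## 6. Invariance

**Proof of Proposition E.** As in [D1], the idea of using commutator norms goes back to Connes. For an operator $Y$, let $\mathcal B_Y$ be the Banach $*$-algebra of operators commuting with $Y$ and $Y^*$ modulo $\mathcal L^p$. This algebra and its matrix algebras are inverse-closed.

Let $\alpha(z)$ be the sum of the Koszul differential of $z-T$ and its adjoint. It is invertible off the Taylor spectrum. Vasilescu's formula [Va] expresses $f(T)$ as an integral of $f$ over a hypersurface surrounding the spectrum. The coefficients of its kernel are polynomials in the entries of $\alpha(z)^{-1}$ and their derivatives. Hence $f(T)\in\mathcal B_Y$ whenever all $T_i\in\mathcal B_Y$.

Taking $Y=T_j$ gives $[F_i(T),T_j^*]\in\mathcal L^p$, so $T_j\in\mathcal B_{F_i(T)}$ for all $j$. Taking $Y=F_i(T)$ then gives the first assertion. The converse follows by applying it to $F^{-1}$ and using the composition law [Pu]. ∎

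For a linear form $L$ we have $\|S_L\|\le\sup_\Omega|L|$. By the spectral mapping theorem and convexity, $S_z$ has Taylor spectrum in $\overline\Omega$. Homogeneous expansion then gives $F(S_z)=S_F$ for $F$ holomorphic near $\overline\Omega$. The same holds for the quotient by any closed submodule of $A^2_\gamma$.

**Proof of Theorem B.** Define $r'$ by $\tanh r'=\tanh(r/2)/\tanh r$. By the Schwarz lemma, $\Phi_a$ maps $D(a,r/2)$ into $D'(\phi a,r')$. The components of $F-F'\circ\Phi_a$, and the functions $q'\circ\Phi_a$ with $q'\in I'$, are sections of $\mathcal I$ on $D(a,r)$. So (R) gives
$$
\omega_{r/2}(F;a)\le\omega_{r'}(F';\phi a).
$$
Together with (U1), this gives
$$
\theta_{r/2,\,Ct}(F;a)\le e^{Ct}\,\theta_{r',t}(F';\phi a).
$$
By (U2) and the Schwarz lemma, $\phi^{-1}$ is uniformly continuous, so $\phi$ maps separated sets to separated sets. Being a homeomorphism, $\phi$ is also proper.

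The necessity argument in Section 5 holds for every radius, in particular for $r'$. Hence the conditions of Theorem A pass from $F'$ to $F$, and by symmetry from $F$ to $F'$. This proves (1) and (2).

For (3), let $\Psi$ be the extension of $\phi^{-1}$. If $S_{z'}$ is $p$-essentially normal, so is $S_\Psi$, by Proposition E. Since $z=\Psi\circ\phi$ on $X$, parts (1) and (2) apply to the pair $z,\Psi$. The other direction is symmetric. ∎

## 7. Proof of Corollary D

**(1)** The boundary faces, that is, the holomorphic arc components of $\partial\Omega$, partition $\partial\Omega$. Each is an open convex subset of a complex affine subspace. A holomorphic map $\Omega\to\overline\Omega$ whose image meets a face has image in that face [Lo].

Let $a_k\in V$ tend to a point $\zeta$ of a face $\mathcal F$, and choose automorphisms with $g_k(0)=a_k$. A subsequence converges locally uniformly to a map into $\mathcal F$. Along it, the balls $D(a_k,r)$ accumulate only on a compact subset $E$ of $\mathcal F$.

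By hypothesis, $z_j-\zeta_j$ is a section of the ideal sheaf generated by $I$ on $\mathcal F$. Given $\varepsilon>0$, Cartan's Theorem B and polynomial approximation on $\mathcal F$ give $q\in I$ with $|z_j-\zeta_j-q|<\varepsilon$ on $E$. The inequality persists on a neighbourhood of $E$ in $\mathbb C^n$. Hence $\omega_r(z;\cdot)\in c_0(V)$ for every $r$, and Theorem A applies.

**(2)** Use a Hermitian norm invariant under the isotropy group. Put $c_*=\max_{\overline\Omega}|z|^2$ and $\delta(z)=c_*-|z|^2$. Then $\delta$ vanishes on the Shilov boundary. Harnack's inequality for the positive pluriharmonic function $c_*-\operatorname{Re}\langle z,a\rangle$ gives
$$
\delta(z)+|z-a|^2\le2\big(c_*-\operatorname{Re}\langle z,a\rangle\big)\le2e^{2d(a,z)}\delta(a). \tag{7.1}
$$
So $\theta_{1,1}(z;\cdot)\lesssim\delta^{1/2}$. By Theorem A(2) with $t=1$, it remains to prove
$$
\delta\in\ell^p(V)\qquad(p>\dim V). \tag{7.2}
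$$

By (L), $0\le\log K(z,z)\le C\log(1/s)$ on the compact set $V\cap\{\delta\ge s/2\}$, for small $s$. Let $W$ be the part in $\Omega$ of an irreducible component of the zero set of $I$, of dimension $e\ge1$. Put $\beta=dd^c\log K(z,z)$.

Let $u$ be a regularized maximum of the plurisubharmonic functions $\log K(z,z)$ and $v=C's^{-1}\log(1/s)\,(s-\delta)$. For large $C'$, on $W$ we have $u=\log K$ where $\delta\ge2s$, and $u=v$ where $s/2\le\delta\le2s/3$. Stokes' theorem on $W$ gives
$$
\int_{W\cap\{\delta>2s\}}\beta^e\le\int_{W\cap\{\delta>s/2\}}(dd^cu)^e=\int_{W\cap\{\delta>s/2\}}(dd^cv)^e\lesssim\big(s^{-1}\log(1/s)\big)^e .
$$
The last step uses that $W$ has finite Euclidean volume.

By invariance of $\beta$ and Lelong's lower volume bound, $\int_{W\cap D(a,\sigma)}\beta^e\ge c(\sigma)>0$ for $a\in W$. By (7.1), $\delta\asymp\delta(a)$ on $D(a,\sigma)$. So a separated subset of $V$ has $O((s^{-1}\log(1/s))^{\dim V})$ points with $\delta>s$. This proves (7.2). ∎

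## 8. The finite exponent can depend on the weight

**Proposition 8.1.** For each integer $k\ge1$ there is a radical ideal on $\mathbb B^3\times\mathbb D$, with $\dim V=2$, whose coordinate tuple has the following properties.

1. It is essentially normal for every weight. If $\min\gamma_i>4k+3$, it is $p$-essentially normal for all $p>2$.
2. It is not $p$-essentially normal if $1\le p\le k/(4+\gamma_1)$.

*Proof.* Use coordinates $(z,w)$, and put $\delta=1-|z|^2$. Consider the algebraic surfaces
$$
W_0=\{z_3=0\},\qquad W_1=\{z:\ 2z_1z_2=1-u^{2k}-u^{2k+1},\ z_3=u^k\text{ for some }u\in\mathbb C\}.
$$
Let $I$ be the ideal of $(W_0\times\{0\})\cup(W_1\times\{\frac12\})$.

(1) On $W_1\cap\mathbb B^3$ we have $|z|^2\ge|2z_1z_2|+|z_3|^2$, so $\delta\le|u|^{2k+1}$. For $y\in W_0\cap\mathbb B^3$ and $z\in W_1\cap\mathbb B^3$, it follows that
$$
e^{-2d(y,z)}\le\frac{\delta(y)\delta(z)}{|1-\langle y,z\rangle|^2}\le\frac{\delta(z)}{1-|z_1|^2-|z_2|^2}\le\frac{\delta(z)}{|z_3|^2}\le\delta(z)^{1/(2k+1)} .
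$$
Combining this with (7.1) in the ball gives $e^{-(2k+2)d(a,b)}\lesssim\delta(a)^{1/2}$ whenever $a$ and $b$ lie in different pieces of $V$.

For small $\delta(a)$, the ball $D(a,2)$ therefore meets only one piece, and $w-w(a)$ is a section of $\mathcal I$ on it. The $z$-coordinates are controlled by (7.1). Hence $\theta_{1,2k+2}\lesssim\delta^{1/2}$ for the coordinate tuple. Now apply (7.2) to $W_0$ and $W_1$ in the ball, and then Theorem A.

(2) Let $u=2^{-j}$ with $j$ large, and define $s>0$ by $2s^2=1-u^{2k}-u^{2k+1}$. For $\vartheta\in u^k\mathbb Z\cap[0,1]$, consider the points of $V$
$$
a=(se^{i\vartheta},se^{-i\vartheta},0,0),\qquad b=(se^{i\vartheta},se^{-i\vartheta},u^k,\tfrac12).
$$
The points $a$ form a separated set. Indeed, for distinct points with the same $j$,
$$
\cosh d(a,a')=1+\frac{2s^2(1-\cos(\vartheta-\vartheta'))}{u^{2k}(1+u)}\ge1+c,
$$
and for different $j$ the values of $\delta$ differ by a factor of at least $4$.

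We also have $\kappa(a,b)^2\asymp u^{4+\gamma_1}$. So (5.1) gives $\eta(a)^2\gtrsim u^{4+\gamma_1}$. As shown in Section 5, $p$-essential normality implies $\eta\in\ell^{2p}(V)$. This forces $\sum_j2^{jk}2^{-jp(4+\gamma_1)}<\infty$, that is, $p>k/(4+\gamma_1)$. ∎

For example, when $k=12$ the quotient is $3$-essentially normal for large weights but not for the unweighted Bergman space. In particular, Douglas's bound $p>\dim V$ does not extend to all essentially normal quotients in higher rank.
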